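\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
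\numberwithin{equation}{section}

\begin{document}

\title[Subconvexity with a saving independent of the rank]{Subconvexity for $SL_n(\Z)$ with a saving independent of the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the bound $L(1/2,F)\ll T^{\frac n4-\frac{n}{8n+4}+\eps}$ for tempered Hecke--Maass cusp forms on $SL_n(\Z)$ whose Langlands parameters all have size $T$, and a bound of the same strength for $GL_{n+1}\times GL_n$. In place of amplification we use an argument of large sieve type, whose spacing problem is governed by the resultant of two polynomials.
\end{abstract}

\maketitle

\section{Introduction}
One of the main uses of a spectral large sieve inequality is to bound $L$-functions. For $SL_3(\Z)$ cusp forms with spectral parameter in a unit box at height $T$, and Dirichlet polynomials of length $M$, Young \cite{Yo} obtained the large sieve constant $(T^5+M+T^2M^{2/3})^{1+\eps}$, building on Blomer and Buttcane \cite{BB1}. The term $M$ is unavoidable for arbitrary coefficients, so even an optimal inequality of this kind returns no more than the convexity bound for a single form. In this article we use the structure of the particular coefficients that come from $L$-functions to get well past that barrier, in every rank.

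We need some notation to state the results. Let $n\geq2$, let $F$ be a Hecke--Maass cusp form on $SL_n(\Z)$, and let $\pi_F$ be the automorphic representation it generates. For $t\in\R$ put $\pi=\pi_F\otimes|\det|^{it}$, so that $L(1/2,\pi)=L(1/2+it,F)$. Write $(i\mu_1,\dots,i\mu_n)$ for the Langlands parameters of $\pi$. We call $\pi$ \emph{tempered} if the $\mu_j$ are real. This holds automatically away from the Weyl chamber walls, and we assume nothing at the finite places. Fix $\kappa>1$, and let $\mathcal F_n(T)$ be the set of tempered $\pi$ with
\begin{equation}
T/\kappa\leq|\mu_j|\leq\kappa T\qquad(1\leq j\leq n).
\end{equation}
The convexity bound on this set is $L(1/2,\pi)\ll T^{n/4+\eps}$. Nelson was the first to improve it for general $n$. A special case of his result reads as follows.

\begin{theorem}[\cite{N2}]\label{thm:Nelson}
For $\pi\in\mathcal F_n(T)$ we have $L(1/2,\pi)\ll T^{\frac n4-\frac{1}{6n^4-4n^3-2n}+\eps}$.
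\end{theorem}

Yang \cite{Ya} has further results in the $t$-aspect. These works use amplification, and the saving tends to zero as $n$ grows. One may ask whether the saving has to deteriorate with the rank. Our main result shows that it does not.

\begin{theorem}\label{thm:main}
For $\pi\in\mathcal F_n(T)$ we have
\begin{equation}
L(1/2,\pi)\ll_{n,\kappa,\eps}T^{\frac n4-\frac{n}{8n+4}+\eps}.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:RS}
Let $\pi\in\mathcal F_n(T)$. Let $\Pi$ be generated by a tempered Hecke--Maass cusp form on $SL_{n+1}(\Z)$ whose Langlands parameters are at most $T^{n/(2n+1)}$ in absolute value. Then
\begin{equation}
L(1/2,\Pi\times\pi)\ll_{n,\kappa,\eps}T^{(n+1)(\frac n4-\frac{n}{8n+4})+\eps}.
\end{equation}
\end{theorem}

In terms of the analytic conductor $C$, both bounds are $C^{\frac14-\frac1{8n+4}+\eps}$. The saving in Theorem \ref{thm:main} is at least $1/10$ and increases to $1/8$. For $SL_3(\Z)$ the exponent is $9/14=3/4-3/28$. This may be compared with $3/4-1/120000$ in \cite{BB2} and $3/4-1/372$ in Theorem \ref{thm:Nelson}; see also \cite{KMS,Sh}. For $n=2$, Theorem \ref{thm:RS} has exponent $6/5$. This was known for fixed self-dual $\Pi$ by Lin, Nunes and Qi \cite{LNQ}, while for general fixed $\Pi$ the best exponent was Han's $9/7$ \cite{Han}. Theorem \ref{thm:main} is weaker than known bounds for $n=2$ \cite{JM}, and in the pure $t$-aspect for $n=3$ \cite{ALM}. Nelson's full theorem also allows ramified and non-tempered representations, which we do not treat.

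The proof begins with the period of a form on $GL_{n+1}$ against a form in $\pi$. For Theorem \ref{thm:main} the first form is an Eisenstein series. Bounding $L$-functions through periods follows \cite{BR,MV}. From Nelson and Venkatesh \cite{NV} and Nelson \cite{N1,N2} we take microlocalized vectors, their approximate invariance under centralizers, the idea of averaging over the centralizer in the smaller group, and the use of Rankin--Selberg theory to control the cusp.

In \cite{N2} the varying form lives on the larger group. Here the larger group carries the auxiliary form, whose coadjoint orbit is essentially the nilpotent cone. Since a nilpotent matrix is conjugate to its positive multiples, we can lower the frequency of the test vector from $T$ to $R=T^{2n/(2n+1)}$. Informally, this places a Dirichlet polynomial of length $T^{n(n+1)/2}$ in a family of size only $R^{n(n+1)/2}$. As in the classical large sieve, Sobolev's inequality then reduces the problem to showing that certain neighborhoods rarely overlap.

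A pleasant feature is that this spacing problem is about factoring real polynomials of degree $2n$, and it can be solved with no loss. At $n=1$ the exponent in Theorem \ref{thm:RS} would be Good's $1/3$ \cite{Go}. The argument may be viewed as a higher rank relative of the methods of Jutila \cite{Ju} and of Bombieri and Iwaniec \cite{BI}.

\section{Preliminaries}
\subsection{Conventions}
We assume $T$ is large. Implied constants depend on $n$, $\kappa$ and $\eps$. The values of $\eps$ and of the large constant $A$ may change from line to line. Put
\begin{equation}
N=n+1,\quad D=\frac{nN}2,\quad W=T^{\frac1{2n+1}},\quad R=\frac TW=W^{2n},\quad\delta=R^{-1/2}=W^{-n}.
\end{equation}
Let $G=GL_N(\R)$, $\overline G=G/\R_{>0}$ and $\Gamma=GL_N(\Z)$. Let $v$ be the column vector with all entries $1$, let $u=(0,\dots,0,1)$, and put
\[
H=\{h\in G: hv=v,\ uh=u\},\qquad \Gamma_H=\Gamma\cap H .
\]
Then $H$ is an $SL_N(\Z)$-conjugate of the usual copy of $GL_n(\R)$, and we identify it with $GL_n(\R)$ by taking the upper left block. Let $B$ be the lower triangular subgroup of $G$, let $B'$ be the upper triangular subgroup of $H$, and let $S=B\cap H$. We have $B\cap B'=\{1\}$, and the Lie algebras satisfy
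\begin{equation}\label{eq:split}
\fg=\fb\oplus\fb',\qquad\fh=\fb'\oplus\fs.
\end{equation}

We use the following facts about a lattice $L\subset\R^d$ with successive minima $\lambda_i$ relative to a symmetric convex body $\cE$ (see \cite{Ca}). First, $\#(L\cap\cE)\asymp\prod_i\max(1,\lambda_i^{-1})$, and any translate of a bounded dilate of $\cE$ contains $\ll\#(L\cap\cE)$ lattice points. Second, $\prod_i\lambda_i\asymp\covol L/\vol\cE$. Third, the minima $\lambda_i^*$ of the dual lattice relative to the polar body satisfy $\lambda_i\lambda^*_{d+1-i}\asymp1$.

\subsection{Automorphic forms}
Let $\pi\in\mathcal F_n(T)$. Let $\Pi$ be either as in Theorem \ref{thm:RS}, with parameters $i\nu_j$, or the Eisenstein representation $|\cdot|^{i\nu_1}\boxplus\dots\boxplus|\cdot|^{i\nu_N}$ with $\nu$ in the set
\[
\Omega=\{\nu\in\R^N: \textstyle\sum_j\nu_j=0,\ 1>\nu_1>\dots>\nu_N>-1\}.
\]
In the second case $L(s,\Pi\times\pi)=\prod_jL(s+i\nu_j,\pi)$. In both cases $|\nu_j|\leq\delta^{-1}$.

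We realize $\Pi_\infty$ by normalized induction from the character $\prod|b_{jj}|^{i\nu_j}$ of $B$, and $\pi_\infty$ by normalized induction from the character $\prod|b_{jj}|^{i\mu_j}$ of $B'$. For odd forms we twist by $\operatorname{sgn}\det$, which affects nothing below. The groups act by right translation. For smooth vectors $f\in\Pi_\infty$ and $f'\in\pi_\infty$, let $\Phi_f$ and $\Psi_{f'}$ be the corresponding forms on $\Gamma\backslash\overline G$ and $\Gamma_H\backslash H$. A cusp form is normalized so that its Whittaker function is the Jacquet integral of the vector times the normalized spherical Whittaker functions at the primes. In the Eisenstein case, $\Phi_f$ is the usual Eisenstein series.

\begin{lemma}[Convexity]\label{lem:convexity}
Let $\omega_\pi$ be the residue of $L(s,\pi\times\widetilde\pi)$ at $s=1$. Then $\omega_\pi\ll T^\eps$, and $L(s,\pi\times\widetilde\pi)\ll T^\eps$ for fixed $s>1$. The same holds for cuspidal $\Pi$. For $|\Re s|\leq1/2$,
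\[
L(1/2+s,\Pi\times\pi)\ll T^{D(1/2-\Re s)+\eps}(1+|s|)^A .
\]
\end{lemma}
This follows from \cite{Li}, the functional equation and the Phragm\'en--Lindel\"of principle.

\begin{lemma}[Norms]\label{lem:norms}
We have $\|\Psi_{f'}\|^2\asymp\omega_\pi\|f'\|^2$, the $L^2$-norm being taken over $|\det h|=1$, and likewise for cuspidal $\Phi_f$. In the Eisenstein case, for $\beta\in C_c^\infty(\Omega)$ and a smooth family of vectors $f_\nu$,
\[
\Big\|\int_\Omega\beta(\nu)\Phi_{f_\nu}\,d\nu\Big\|^2\asymp\int_\Omega|\beta(\nu)|^2\|f_\nu\|^2d\nu .
\]
\end{lemma}
\begin{proof}
Let $\mathcal W$ be the Jacquet integral of $f'$, let $N_n$ be the upper unipotent subgroup, and put
\[
J(s)=\int_{N_n\backslash GL_n(\R)}|\mathcal W(g)|^2\exp\big(-\pi|(0,\dots,0,1)g|^2\big)|\det g|^s\,dg .
\]
By Rankin--Selberg theory \cite{JS}, for $s>1$,
\begin{equation}\label{eq:RSnn}
\int_{|\det h|=1}|\Psi_{f'}(h)|^2\sum_{0\neq x\in\Z^n}|xh|^{-ns}dh=c_n(s)L(s,\pi\times\widetilde\pi)J(s),
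\end{equation}
where $c_n(s)$ is independent of $\pi$, and is positive and continuous for $s\geq1$. Taking residues shows that $\|\Psi_{f'}\|^2$ is a constant times $\omega_\pi J(1)$. Hence $J(1)$ is an invariant form, and so is a multiple of $\|f'\|^2$. On the spherical vector, the factor $\prod_{j\neq k}\Gamma_\R(1+i\mu_j-i\mu_k)$ in Stade's formula \cite{St} cancels against the normalization of the Jacquet integral. The multiple therefore depends only on $n$. The last assertion is part of Langlands' spectral decomposition; see \cite{MW}, and \cite{La} for smooth vectors.
\end{proof}

\begin{lemma}[Period formula]\label{lem:period}
Suppose that $ff'$ has compact support in $H$, and put
\[
\Lambda(s)=\int_Hf(h)f'(h)|\det h|^sdh .
\]
Let $P(y)$ be the integral of $\Phi_f\Psi_{f'}$ over the part of $\Gamma_H\backslash H$ where $|\det h|=y$. Then $I(s)=\int_0^\infty P(y)y^{s-1}dy$ converges for all $s$ and decays rapidly in vertical strips. For $|\Re s|\leq1/2-\eps$,
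\begin{equation}\label{eq:period}
|I(s)|\asymp z_\Pi^{-1}\,|L(1/2+s,\Pi\times\pi)\Lambda(s)|\prod_{(j,k)}(1+|\Im s+\nu_j+\mu_k|)^{\Re s}.
\end{equation}
The product is over a certain set of $D$ pairs. Here $z_\Pi=1$ if $\Pi$ is cuspidal, and otherwise $z_\Pi=\prod_{j<k}|\zeta(1+i\nu_j-i\nu_k)|$.
\end{lemma}
\begin{proof}
The integral $P(y)$ converges since $\Psi_{f'}$ decays rapidly. Unfold it by expanding $\Phi_f$ in a Fourier series, one column at a time. At each step the zero frequency is invariant under the unipotent radical of a proper parabolic subgroup of $GL_n$, so it is killed by $\Psi_{f'}$. Thus $\Pi$ need not be cuspidal (see also \cite{IY}). For large $\Re s$ we find that $I(s)$ is $L(1/2+s,\Pi\times\pi)$ times the archimedean Rankin--Selberg integral $Z(1/2+s)$, times a constant of modulus $\asymp z_\Pi^{-1}$. This product is entire and decays rapidly in vertical strips, by \cite{Ja} and the holomorphy of the completed $L$-function. Mellin inversion gives the convergence claim.

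Li, Liu, Su and Sun \cite[Theorem 1.6(b)]{LLSS} prove the following for principal series induced from unitary characters $\chi_j$ and $\chi'_k$. If $|\Re s|<1/2$, then the integral of $ff'|\det|^s$ over the open $GL_n$-orbit on the product of the two flag varieties equals
\[
\pm\prod_{j+k\leq N}\gamma(1/2+s,\chi_j\chi_k')\cdot Z(1/2+s),
\]
where $\gamma$ is Tate's gamma factor. The open orbit is unique \cite[Lemma 1.1]{LLSS}, and our base point lies in it because $B\cap B'=\{1\}$. Passing from their fixed base point to ours changes the integral by a factor of modulus $\asymp1$. Stirling's formula now gives \eqref{eq:period}.
\end{proof}

\begin{lemma}[Mass in the cusp]\label{lem:cusp}
Suppose that $\|\mathcal Df'\|\ll_{\mathcal D}T^{A\deg\mathcal D}$ for all $\mathcal D$ in the enveloping algebra of $\fh$. Let $\cE\subset\R^n$ be a symmetric convex body lying between the balls of radii $T^{-A}$ and $T^A$. There is $\eta=\eta(n,A,\eps)>0$ such that for $0<\lambda\leq1$,
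\[
\int_{|\det h|=1}|\Psi_{f'}(h)|^2\,\#\{0\neq x\in\Z^n:xh\in\lambda\cE\}\,dh\ll T^\eps\lambda^{n+\eta}\vol\cE .
\]
The same holds with $\Z^nh$ replaced by its dual lattice.
\end{lemma}
\begin{proof}
Enclose $\cE$ in an ellipsoid of comparable volume. Translating $f'$ by an element of $SL_n(\R)$ with entries $T^{O(1)}$ only changes $A$, so we may assume that $\cE$ is a ball. By \eqref{eq:RSnn} and Lemma \ref{lem:convexity}, it suffices to show that $J(1+\eta/n)\ll T^\eps$. We know that $J(1)\ll1$, so by H\"older's inequality it suffices to show that $J(3)\ll T^{O(1)}$.

Use Iwasawa coordinates $g=zak$, with $a=\operatorname{diag}(a_1,\dots,a_{n-1},1)$. The integral over the central variable $z$ gives a constant. Multiplying $\mathcal W(ak)$ by $a_j/a_{j+1}$ is the same, up to a constant, as applying $\Ad(k^{-1})E_{j,j+1}$ to $\mathcal W$. Since $\det a$ is a monomial in these ratios, $J(3)$ is bounded by the sum of the values $J(1)$ for finitely many derivatives of $f'$.

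For the dual lattice, apply the same argument to the form $\Psi_{f'}({}^th^{-1})$ in $\widetilde\pi$.
\end{proof}

\subsection{Resultants}
For polynomials $U,V$ of degree $n$ in a variable $w$, let $\Res(U,V)$ be their resultant, and put
\[
\mathcal G(U,V)=\frac1{|\Res(U,V)|}\Big(\frac1{|U(0)|}+\frac1{|V(0)|}\Big).
\]
\begin{lemma}\label{lem:res}
Let $\mathcal U$ be a compact set of real monic polynomials of degree $n$ with $w^n\notin\mathcal U$. There is a neighborhood of $w^{2n}$, among the real monic polynomials of degree $2n$, with the following property. If $E$ lies in this neighborhood, and $V(U)$ is the quotient in the Euclidean division of $E$ by $U$, then for $0<\sigma<1$,
\[
\int_{\mathcal U}\mathcal G(U,V(U))^\sigma dU\ll_{\mathcal U,\sigma}1 .
\]
\end{lemma}
\begin{proof}
We first show that $\mathcal G^\sigma$ is locally integrable on the space of all monic pairs $(U,V)$. Let $U$ have distinct roots $u_i$, and put $\Delta=\prod_{i<j}|u_i-u_j|$. The affine map $V\mapsto(V(u_i))_i$, with values in $\R[w]/(U)\cong\R^{r_1}\times\mathbb C^{r_2}$, has Jacobian $\asymp\Delta$. Hence $\int|\Res(U,V)|^{-\sigma}dV\ll\Delta^{-1}$ over bounded sets. In root coordinates $dU\asymp\Delta\,du$, and $|U(0)|^{-\sigma}=\prod|u_i|^{-\sigma}$ is locally integrable for $du$. The term with $V(0)$ is symmetric.

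Let $p(U,V)\in\R^n$ consist of the first $n$ power sums of the roots of $UV$. By Newton's identities, the graph of $V(\cdot)$ is a fiber of $p$ over a point near $0$. By compactness it suffices to work near one pair $(U^\circ,V^\circ)$ with $p(U^\circ,V^\circ)=0$ and $U^\circ\neq w^n$. Let $z_1,\dots,z_k$ be the distinct nonzero roots of $U^\circ V^\circ$, with multiplicities $e_i$. Then $k\geq1$ and $\sum_ie_iz_i^l=0$ for $1\leq l\leq n$. By the Vandermonde determinant, $k>n$.

For $(U,V)$ near this pair, let $(U,V)^\xi$ be obtained by adding $\xi_i$ to all roots of $U$ and $V$ near $z_i$. Here the $\xi_i$ are small and compatible with complex conjugation. The result is smooth in $(U,V,\xi)$, since factorization into coprime factors is smooth. Differences of roots within a cluster do not change, and roots near $0$ do not move. Therefore $\mathcal G((U,V)^\xi)\asymp\mathcal G(U,V)$.

The derivative of $p$ in $\xi$ at the base point is the matrix $(le_iz_i^{l-1})$, which has rank $n$. Restrict $\xi$ to a real $n$-dimensional subspace on which this derivative is invertible. Then $(U,\xi)\mapsto(U,V(U))^\xi$ is injective with Jacobian $\asymp1$ on a fixed neighborhood of $(U^\circ,0)$, uniformly for $E$ near $w^{2n}$. Averaging over $\xi$ bounds our integral near $U^\circ$ by a local integral of $\mathcal G^\sigma$ over the space of all pairs.
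\end{proof}

\section{Definitions of the test vectors and their symmetries}
For an $N\times N$ matrix $X$, put
\[
\|X\|=\max_{j,k}W^{k-j}|X_{jk}|.
\]
This is the maximum norm of a diagonal conjugate of $X$. Thus the usual estimates for products and exponentials hold uniformly in $W$, and the unit ball of $\fg$ has volume $\asymp1$. All estimates for matrices refer to this norm.

The projection $\fg\to\fb'$ keeps the entries above the diagonal, and adjusts the diagonal to make the row sums vanish. So the projections in \eqref{eq:split} are uniformly bounded. Let $\cV_1$ and $\cV_2$ be the volumes of the balls of radius $\delta$ in $\fb'$ and $\fs$. Using the coordinates $X_{jk}$ with $j\leq n$ and $k\geq2$ on $\fh$, we find
\begin{equation}\label{eq:vol}
\cV_1\cV_2\asymp\vol\{X\in\fh:\|X\|\leq\delta\}\asymp(\delta/W)^{n^2}=R^{-D}.
\end{equation}

Let $m_j=\mu_j/T$, so $|m_j|\asymp1$. Define a summation operator $\theta$ and a difference operator $\Xi$ on column vectors by
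\[
(\theta x)_k=\sum_{j<k}m_jx_j,\qquad(\Xi x)_j=\frac{x_{j+1}-x_j}{m_j}\quad(j\leq n),\qquad(\Xi x)_N=0 .
\]
Then $\theta\in\fb$, $\Xi\in\fb'$, and $\|W\theta\|,\|\Xi/W\|\ll1$. With $e_j$ the standard basis vectors,
\begin{equation}\label{eq:thetaXi}
\theta\Xi=1-v\,{}^te_1,\qquad\Xi\theta=1-e_Nu .
\end{equation}
Put $\tau(X)=T\tr(\theta X)=\sum_{j<k}\mu_jX_{jk}$. Then $|\tau(X)|\ll\delta^{-2}\|X\|$. Moreover $\tau$ vanishes on $\fb$, and $\tau(Z)=-\sum_j\mu_jZ_{jj}$ for $Z\in\fb'$. For $l\geq1$ we have
\begin{equation}\label{eq:central}
\tau([\theta^l,\fg])=0,\qquad\tau([\Xi^l,\fh])=0 .
\end{equation}
The first identity is clear. The second follows for $l=1$ from \eqref{eq:thetaXi}, since $Xv=0$ and $uX=0$ for $X\in\fh$. In general, use $[\Xi^l,X]=[\Xi,\sum_{i+j=l-1}\Xi^iX\Xi^j]$.

We treat the two representations together. Let $(\fp,\fq,\sigma)$ be $(\fb,\fb',\tau)$ for $\Pi_\infty$, and $(\fb',\fs,-\tau)$ for $\pi_\infty$. Let $\chi$ be the inducing character, including the modulus factor. In both cases $\sigma$ vanishes on $[\fq,\fq]$, and the functional $\chi_0=d\chi-i\sigma$ on $\fp$ satisfies $|\chi_0(X)|\ll\delta^{-1}\|X\|$.

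Fix a small constant $c>0$. Call a vector \emph{adapted} if it is given by
\[
p\exp(\delta Z)\longmapsto\chi(p)e^{i\delta\sigma(Z)}\psi(Z)\qquad(Z\in\fq),
\]
for $p$ in the inducing subgroup, and vanishes elsewhere. Here the amplitude $\psi$ must be supported on $\|Z\|\leq c$, and its derivatives of each fixed order along unit vectors must be $O(1)$. The norm of such a vector can be computed by integrating over $\exp\fq$ with right Haar measure. So adapted vectors have squared norm $\ll\cV_1$ in $\Pi_\infty$, and $\ll\cV_2$ in $\pi_\infty$.

From now on $f\in\Pi_\infty$ and $f'\in\pi_\infty$ are adapted vectors whose amplitudes are nonnegative, equal to $1$ for $\|Z\|\leq c/2$, and independent of $\nu$.

\begin{lemma}\label{lem:local}
We have $|\Lambda(0)|\gg R^{-D}$, and $\Lambda(s)\ll R^{-D}$ for $|\Re s|\leq1$.
\end{lemma}
\begin{proof}
Suppose that $f(h)f'(h)\neq0$. Then $h=b\exp Z=b'\exp X$, where $b\in B$, $b'\in B'$, $Z\in\fb'$, $X\in\fs$ and $\|Z\|,\|X\|\leq c\delta$. Necessarily $b\in S$. By the inverse function theorem,
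\[
b'^{-1}b=\exp X\exp(-Z)=\exp Z_1\exp X_1,
\]
with $Z_1\in\fb'$ and $X_1\in\fs$ satisfying $Z_1=-Z+O(c^2\delta^2)$ and $X_1=X+O(c^2\delta^2)$. As $B'\cap S=\{1\}$, we get $b'=\exp(-Z_1)$ and $b=\exp X_1$. Hence $\|h-1\|\ll\delta$, and $f(h)f'(h)$ is the product of the two amplitudes and of
\[
e^{i\tau(Z+Z_1)}(1+O(c))=1+O(c).
\]
Both amplitudes equal $1$ if $\|h-1\|$ is a sufficiently small multiple of $\delta$. The lemma follows from \eqref{eq:vol}.
\end{proof}

\begin{lemma}\label{lem:adapted}
If $X\in\fp\oplus\fq$ and $\|X\|\ll1$, then $\delta(X-i\sigma(X))$ preserves adapted vectors. So does $X-i\sigma(X)$ itself, when $1\leq l\leq n$ and $X=(W\theta)^l$ acts on $\Pi_\infty$, or $X=(\Xi/W)^l$ acts on $\pi_\infty$.
\end{lemma}
\begin{proof}
Write $X_Z=\Ad(\exp\delta Z)X=X_Z^{\fp}+X_Z^{\fq}$. Then
\[
\exp(\delta Z)\exp(tX)=\exp(tX_Z^{\fp})\exp(tX_Z^{\fq})\exp(\delta Z)+O(t^2).
\]
So $X-i\sigma(X)$ replaces the amplitude $\psi$ by
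\[
\big(i\sigma(X_Z-X)+\chi_0(X_Z^{\fp})\big)\psi(Z)+\delta^{-1}\partial_{Z^*}\psi(Z),\qquad Z^*=\frac{\ad\delta Z}{e^{\ad\delta Z}-1}X_Z^{\fq}.
\]
We have $X_Z=X+\delta[Z,X]+O(\delta^2)$, and this expansion may be differentiated in $Z$. Hence all the coefficients, and their derivatives, are $O(\delta^{-1})$. For the special elements we have $X\in\fp$ and $\chi_0(X)\ll1$, while $\sigma([Z,X])=0$ by \eqref{eq:central}. The coefficients and their derivatives are then $O(1)$.
\end{proof}

Let $\Psi=\Psi_{f'}$. Let $\Phi=\Phi_f$ in the cuspidal case. In the Eisenstein case let $\Phi=\int_\Omega\beta(\nu)\Phi_f\,d\nu$, where $\beta\in C_c^\infty(\Omega)$ and $\|\beta\|_2=1$. Let $\mathcal J$ be the set of products
\[
j=\exp(X)\exp(\delta Z),\qquad X=\sum_{l=1}^nx_l(W\theta)^l,\quad|x_l|\leq1,\quad Z\in\fg,\quad\|Z\|\leq1,
\]
and let $dj$ be the probability measure coming from Lebesgue measure in $x$ and $Z$.

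\begin{lemma}\label{lem:Sobolev}
There is a function $\cA\geq0$ on $\Gamma\backslash\overline G$ such that
\begin{equation}\label{eq:SobG}
|\Phi(g)|^2\ll\int_{\mathcal J}\cA(gj)\,dj,\qquad\int_{\Gamma\backslash\overline G}\cA\ll T^\eps\cV_1 .
\end{equation}
There is also a sum $\cB$ of $O(1)$ functions $|\Psi_{f''}|^2$, with $f''$ adapted, such that
\begin{equation}\label{eq:SobH}
|\Psi(h)|^2\ll\avg_a\cB(ha^{-1}),\qquad a=1+\sum_{l=1}^nt_l(\Xi/W)^l .
\end{equation}
The average may be taken over any box $|t_l|\leq\gamma_l$ with $0<\gamma_l\leq c$.
\end{lemma}
\begin{proof}
Apply Sobolev's inequality to $x\mapsto\Phi(g\exp X)$. This bounds $|\Phi(g)|^2$ by the average over $x$ of finitely many terms $|\Phi_1(g\exp X)|^2$. By Lemma \ref{lem:adapted}, each $\Phi_1$ is formed in the same way as $\Phi$ from adapted vectors.

Next consider $Z\mapsto e^{-i\delta\tau(Z)}\Phi_1(g\exp X\exp\delta Z)$. Differentiation along a unit vector $Z_0$ has the effect of applying
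\[
\delta(Z_1-i\tau(Z_1))+i\delta\tau(Z_1-Z_0)
\]
to $\Phi_1$, where $Z_1=Z_0+O(\delta)$ depends smoothly on $Z$. The last term and its derivatives are $O(1)$. A second use of Sobolev's inequality, with Lemmas \ref{lem:adapted} and \ref{lem:norms}, gives \eqref{eq:SobG}.

By the Cayley--Hamilton theorem, the $(\Xi/W)^l$ with $1\leq l\leq n$ span a commutative algebra with bounded structure constants. Differentiating $e^{-i\tau(\log a)}\Psi(ha^{-1})$ in $t_l$ has the effect of applying $-(X+i\tau(X))$ to $\Psi$, where $X=a^{-1}(\Xi/W)^l$. This $X$ is a combination of the $(\Xi/W)^k$ whose coefficients have bounded derivatives. Rescaling the box to the unit cube only decreases derivatives, so \eqref{eq:SobH} follows in the same way.
\end{proof}

\section{Reduction to a spacing problem}
To a column vector $x$ and a row vector $y$ we attach the polynomials
\[
U_x(z)=\sum_{k=0}^n(u\theta^{n-k}x)z^k,\qquad V_y(z)=\sum_{k=0}^n(y\theta^{n-k}v)z^k .
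\]
We write $[U]_k$ for the $k$th coefficient of $U$. A direct computation gives
\[
U_v=V_u=Q(z):=\prod_{j=1}^n(z+m_j).
\]
Modulo $z^N$ we have $U_{\theta x}\equiv zU_x$ and $V_{y\theta}\equiv zV_y$. Since $|Q(0)|\asymp1$, both maps are isomorphisms onto the polynomials of degree at most $n$, bounded with bounded inverses in the usual norms. Checking on the bases $\theta^iv$ and $u\theta^j$ shows that
\begin{equation}\label{eq:product}
U_xV_y\equiv Q\sum_{k=0}^n(y\theta^{n-k}x)z^k\pmod{z^N}.
\end{equation}
In particular $yx=\langle U_x,V_y\rangle$, where $\langle U,V\rangle=[UV/Q]_n$. By \eqref{eq:thetaXi}, both $x\mapsto\Xi x$ and $y\mapsto y\Xi$ become the operator
\begin{equation}\label{eq:Xi}
U\longmapsto\frac1z\Big(U-\frac{U(0)}{Q(0)}Q\Big).
\end{equation}

For $h\in H$, define mutually dual lattices
\[
L(h)=\{U_{h^{-1}x}:x\in\Z^N\},\qquad L^*(h)=\{V_{yh}:y\in\Z^N\}.
\]
Their covolumes are $\asymp|\det h|^{-1}$ and $\asymp|\det h|$. They split as
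\[
L(h)=L_0(h)\oplus\Z Q,\qquad L^*(h)=L_0^*(h)\oplus\Z Q,
\]
where $L_0(h)$ and $L_0^*(h)$ consist of the elements of degree less than $n$. For $U^\flat,V^\flat$ of degree less than $n$,
\begin{equation}\label{eq:pairing}
\langle U^\flat+bQ,V^\flat+b'Q\rangle=\langle U^\flat,V^\flat\rangle+bb'.
\end{equation}
We regard $\zeta>0$ as a central element of $H\cong GL_n(\R)$. Then $L_0(h\zeta)=\zeta^{-1}L_0(h)$ and $L_0^*(h\zeta)=\zeta L_0^*(h)$.

Fix a large constant $C_0$. Let $\cN(h)$ be the number of $(U,V)\in L(h)\times L^*(h)$ such that $\langle U,V\rangle=1$ and
\begin{equation}\label{eq:conditions}
|[U]_k|,\ |[V]_k|\leq C_0W^k,\qquad|[UV-Q^2]_k|\leq C_0W^{k-n}\qquad(0\leq k\leq n).
\end{equation}
The pair $(Q,Q)$ shows that $\cN(h)\geq1$. Let $H_Y=\{h\in H:Y/2\leq|\det h|\leq2Y\}$.

\begin{prop}\label{prop:sieve}
For every $Y>0$ we have
\[
\int_{\Gamma_H\backslash H_Y}\frac{|\Phi(h)|^2}{\cN(h)}\,dh\ll T^\eps\cV_1 .
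\]
\end{prop}
\begin{proof}
We first show that the image of $dh\,dj$ under $(h,j)\mapsto hj\in\overline G$ has bounded density. The element $\exp(\delta Z)\in\overline G$ has density $\ll\delta^{1-N^2}$. Suppose that $g=\lambda h\exp(X)\exp(\delta Z)$ with $\lambda>0$. Then $ug=\lambda u\exp(X)\exp(\delta Z)$. The last entry of $u\exp X$ is $1$. Its $(N-l)$th entry is $W^l$ times the sum of $m_n\cdots m_{N-l}\,x_l$ and a polynomial in $x_1,\dots,x_{l-1}$ with bounded coefficients. So $g$ determines $\lambda$ up to a factor $1+O(\delta)$, and determines $x$ up to $O(\delta)$. Given $g$ and $x$, any two choices of $h$ satisfy $\|h_1^{-1}h_2-1\|\ll\delta$. By \eqref{eq:vol}, the density is
\[
\ll\delta^{1-N^2}\delta^n(\delta/W)^{n^2}=\delta^{-n}W^{-n^2}=1 .
\]

Let $k(g)$ be the density of the image of $\cN(h)^{-1}dh\,dj$, with $h$ restricted to $H_Y$. By \eqref{eq:SobG}, our integral is
\[
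\ll\int_{\Gamma\backslash\overline G}\cA(g)\sum_{\gamma\in\Gamma_H\backslash\Gamma}k(\gamma g)\,dg .
\]
Suppose that $M$ cosets satisfy $\gamma g\in H_Y\mathcal J$ in $\overline G$. We claim that $\cN(h)\geq M$ whenever $\gamma g=hj$ with $h\in H_Y$. Then each $k(\gamma g)$ is $O(1/M)$, the inner sum is $O(1)$, and the proposition follows.

To prove the claim, let also $\gamma'g=h'j'$, and put $\gamma_1=\gamma'\gamma^{-1}$ and $j_1=jj'^{-1}$. In $G$ we have $\gamma_1h=\lambda h'j_1^{-1}$, and taking determinants gives $\lambda\asymp1$. The pair
\[
x=h^{-1}\gamma_1^{-1}v=\lambda^{-1}j_1v,\qquad y=u\gamma_1h=\lambda uj_1^{-1}
\]
determines the coset of $\gamma'$. It satisfies $yx=1$ and $(U_x,V_y)\in L(h)\times L^*(h)$. Now $\|j_1^{\pm1}\|\ll1$, and $j_1$ is within $O(\delta)$ of a matrix commuting with $\theta$. Also $\|\theta^{n-k}\|\ll W^{k-n}$, and $|uXv|\ll W^n\|X\|$ for every matrix $X$. Therefore $[U_x]_k,[V_y]_k\ll W^k$, and $y\theta^{n-k}x=[Q]_k+O(\delta W^k)$. By \eqref{eq:product}, the conditions \eqref{eq:conditions} hold if $C_0$ is large enough.
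\end{proof}

\section{The spacing problem}
This section shows that $\cN(h)$ is essentially bounded on average.

\begin{prop}\label{prop:spacing}
If $W^{-D}\leq Y\leq W^D$, then
\[
\int_{\Gamma_H\backslash H_Y}|\Psi(h)|^2\cN(h)\,dh\ll T^\eps\cV_2 .
\]
\end{prop}

Put $r_0=\max(Y,1/Y)^{1/D}$, so that $1\leq r_0\leq W$. For $r_0\leq r\leq C_0W$, let $\Box_r$ be the box of polynomials with $|[U]_k|\leq r^k$ for $0\leq k\leq n$. Set
\[
\ell_1=Y^{-1/N}r^{-n/2},\qquad\ell_2=Y^{1/N}r^{-n/2}.
\]
Then $\ell_1\ell_2=r^{-n}$ and $\max(\ell_1,\ell_2)=(r_0/r)^{n/2}\leq1$. The bodies $\ell_1\Box_r$ and $\ell_2\Box_r$ are polar to each other under $\langle\,,\rangle$, up to constants. For $|\det h|\asymp Y$, their volumes are comparable to the covolumes of $L(h)$ and $L^*(h)$. Put
\[
K_1=\#(L(h)\cap\ell_1\Box_r),\qquad K_2=\#(L^*(h)\cap\ell_2\Box_r),\qquad\cK_r(h)=K_1K_2 .
\]
We first bound $\cK_r$ on average, and then bound $\cN$ in terms of $\cK_r$.

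\subsection{The shape of the lattices}
For a function $\phi\geq0$, write $\mathbb E[\phi]$ for the integral of $\cV_2^{-1}\cB\phi$ over the part of $\Gamma_H\backslash H$ where $|\det h|\asymp Y$. The constants in this range may be enlarged finitely many times. Since $\cB$ is invariant under the center of $H$, we may insert an average over $\zeta\in[1/2,2]$ at will.

\begin{lemma}\label{lem:shape}
We have $\mathbb E[\cK_r]\ll T^\eps$.
\end{lemma}
\begin{proof}
Lemma \ref{lem:norms} gives $\mathbb E[1]\ll T^\eps$. By Lemma \ref{lem:adapted}, we may apply Lemma \ref{lem:cusp} to any adapted vector divided by $\cV_2^{1/2}$. Thus, if $L_0$ is $L_0(h)$ or $L_0^*(h)$, and $\cE$ and $\lambda$ are as in that lemma,
\begin{equation}\label{eq:first}
\mathbb E\big[\#((L_0\smallsetminus0)\cap\lambda\cE)\big]\ll T^\eps\lambda^{n+\eta}\vol\cE/\covol L_0 .
\end{equation}

Let $(L,\ell,\ell')$ be $(L(h),\ell_1,\ell_2)$ or $(L^*(h),\ell_2,\ell_1)$, and write $L=L_0\oplus\Z Q$. Let $\lambda_i$ be the minima of $L$ relative to $\ell\Box_r$. We claim that for $\lambda$ below a small constant,
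\begin{equation}\label{eq:short}
\mathbb E[1_{\lambda_1\leq\lambda}]\ll T^\eps\lambda^{n+\eta}(\lambda+\ell').
\end{equation}
We count the nonzero points of $L$ in $\lambda\ell\Box_r$. Note that $\covol L_0\asymp\ell^Nr^D$. The part of $\ell\Box_r$ of degree less than $n$ has volume $\asymp\ell'\covol L_0$. By \eqref{eq:first}, the points of $L_0$ contribute $\ll T^\eps\lambda^{n+\eta}\ell'$.

After inserting the average over the center, the other points have the form $\zeta U^\flat+bQ$ with $b\neq0$. The constant term gives $\zeta U^\flat(0)+bQ(0)\ll\lambda\ell$. So $|b|\asymp|U^\flat(0)|$, and each $b$ confines $\zeta$ to a set of measure $\ll\lambda\ell/|b|$. Hence each $U^\flat$ has total weight $\ll\lambda\ell$. Also $U^\flat$ is nonzero and lies in $2\lambda\ell$ times the projection of $\Box_r$ along $Q$. This projection has volume $\ll r^D$. By \eqref{eq:first}, these points contribute $\ll T^\eps\lambda^{n+1+\eta}$, which proves \eqref{eq:short}.

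By duality $K_1\asymp K_2$. Moreover, with $k=\lfloor N/2\rfloor$, at least one of the two lattices has $\lambda_{k+1}\gg1$. For that lattice,
\[
\cK_r\ll\prod_{i\leq k}\bar\lambda_i^{-2},\qquad\bar\lambda_i=\min(\lambda_i,1).
\]
If $\lambda_k\geq\ell'$, this is $\ll\bar\lambda_1^{-n}/\max(\bar\lambda_1,\ell')$, because $2k-1\leq n$. A dyadic summation of \eqref{eq:short} bounds the contribution of this case by $T^\eps$.

If $\lambda_k<\ell'$, the first $k$ minimal vectors have $|[U]_n|<\ell\ell'r^n=1$, so they lie in $L_0$. Enlarge the part of $\ell\Box_r$ of degree less than $n$ to a dilate $\cE$ with $\vol\cE\asymp\covol L_0$. Then $\cK_r\ll\#(L_0\cap\cE)^2$. The same duality argument, now in dimension $n$, bounds this by $1+\lambda_0^{-n}+(\lambda_0^*)^{-n}$. Here $\lambda_0$ and $\lambda_0^*$ are the first minima of $L_0$ and its dual, relative to $\cE$ and its polar. A dyadic summation of \eqref{eq:first} completes the proof.
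\end{proof}

\subsection{Dyadic decomposition}
Assume that $Y\leq1$, so $\ell_2\leq\ell_1$. For $Y>1$ the argument is the same, with $U$ and $V$ interchanged and with $a$ and $\zeta$ replaced by their inverses.

Let $C_1$ be a sufficiently large constant, and put $s(U)=\max_{1\leq k\leq n}|[U]_k|^{1/k}$. Split
\[
\cN=\cN_{\rm in}+\sum_r\cN_r .
\]
Here $\cN_{\rm in}$ counts the pairs with $s(U)\leq C_1r_0$, and $\cN_r$ counts those with $r<s(U)\leq2r$. There are $O(\log T)$ dyadic values $C_1r_0\leq r\leq C_0W$.

The case $k=0$ of \eqref{eq:conditions} gives $|U(0)|\asymp1$. So if $s(U)\ll r$, then \eqref{eq:conditions} confines $V$ to a translate of $O(r^{-n})\Box_r$ determined by $U$. Taking $r=r_0$, where $\ell_1=1$ and $\ell_2=r_0^{-n}$, we obtain
\begin{equation}\label{eq:inner}
\cN_{\rm in}(h)\ll\cK_{r_0}(h).
\end{equation}

Now fix $r\geq C_1r_0$. Both $\ell_1$ and $1/r$ are then as small as we please. For the rest of this section we replace each polynomial $U(z)$ by $w^nU(1/(rw))$, keeping its name. Then $\Box_r$ becomes the unit cube, and $Q=m_1\cdots m_nw^n+O(1/r)$. By \eqref{eq:Xi}, the operator $\Xi/r$ becomes multiplication by $w$ modulo the monic polynomial
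\[
q(w)=wQ(w)/(m_1\cdots m_n).
\]
Put $\rho=r/(C_0W)\leq1$. The pairs counted by $\cN_r$ have the following two properties.
\begin{enumerate}
\item[(i)] $U$ lies in a fixed compact set of polynomials of exact degree $n$, containing no multiple of $w^n$.
\item[(ii)] $[UV-Q^2]_{n+l}\ll\ell_1\ell_2\rho^l$ for $0\leq l\leq n$.
\end{enumerate}
Call a pair of real polynomials of degree at most $n$ \emph{admissible} if it satisfies (i) and (ii). Let $V^*(U)$ be the quotient in the Euclidean division of $Q^2$ by $U$. Admissible pairs have $V=V^*(U)+O(\ell_1\ell_2)$.

Let $\mathfrak A$ be the box of elements
\[
a=1+\sum_{l=1}^na_lw^l,\qquad|a_l|\leq\alpha_l:=c\min(\rho^l,\ell_2),
\]
in $\R[w]/(q)$. Substituting $w=\Xi/r$ identifies it with a box allowed in \eqref{eq:SobH}. Replacing $h$ by $ha$ sends $(U,V)$ to
\[
(U_a,V_a)=(a^{-1}U\bmod q,\ aV\bmod q).
\]
Let $P(U,V)$ be the proportion of $a\in\mathfrak A$ for which $(U_a,V_a)$ is admissible.

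\begin{lemma}\label{lem:volume}
If $P(U,V)\neq0$, then $U$ satisfies \textup{(i)} with a slightly larger compact set, and $V=V^*(U)+O(\ell_2)$. Moreover, for any $U'=U+O(\ell_1)$ and $V'=V+O(\ell_1)$,
\[
P(U,V)\ll\ell_1^n/|\Res(U',V')| .
\]
\end{lemma}
\begin{proof}
For $i,j\geq1$, the polynomial $w^{i+j}\bmod q$ has bounded coefficients, and involves only powers $w^l$ with $1\leq l\leq i+j$. For those powers $\alpha_i\alpha_j\leq c\alpha_l$. Summing a geometric series, we get $[a^{-1}]_l\ll\alpha_l$ for $l\geq1$. In particular $a^{\pm1}=1+O(\ell_2)$, which gives the first assertion.

Let $\mathcal X=\{0,\ell_1,\dots,n\ell_1\}$. For constants $x,x'\in\mathcal X$, consider the perturbed pair
\[
\widetilde U=(U+x)_a=U_a+xa^{-1},\qquad\widetilde V=(V+x')_a=V_a+x'a .
\]
For $l\geq1$, the coefficient of $w^{n+l}$ in $\widetilde U\widetilde V-U_aV_a$ is a sum of terms that each contain $x$ or $x'$ and a coefficient of $a^{\pm1}$ of index at least $l$. Also $\ell_1\ell_2\rho^l\ll\ell_1\alpha_l$. So whenever $(U_a,V_a)$ is admissible,
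\begin{equation}\label{eq:box}
[\widetilde U\widetilde V-Q^2]_{n+l}\ll\ell_1\alpha_l\qquad(1\leq l\leq n).
\end{equation}

For each $a$ we can choose $x$ and $x'$ so that
\begin{equation}\label{eq:reslower}
|\Res(\widetilde U,\widetilde V)|\gg|\Res(U',V')| .
\end{equation}
Indeed, the $n$ roots of $V'$ are bounded, so at each of them at most one $x\in\mathcal X$ makes $|\widetilde U|<\ell_1/4$. Choose $x$ avoiding these values. Since $U'-\widetilde U=O(\ell_1)$, we have $|U'|\ll|\widetilde U|$ at all roots of $V'$. Hence $|\Res(U',V')|\ll|\Res(\widetilde U,V')|$. Now choose $x'$ in the same way, using the roots of $\widetilde U$.

Fix $x$ and $x'$, and consider the map $a\mapsto([\widetilde U\widetilde V]_{n+l})_{1\leq l\leq n}$. We claim that its Jacobian has modulus $\asymp|\Res(\widetilde U,\widetilde V)|$. We may differentiate in the directions $aw^k\bmod q$, for $1\leq k\leq n$. Let $A_k$ and $B_k$ be the quotients of $w^k\widetilde U$ and $w^k\widetilde V$ by $q$. The derivative of $\widetilde U\widetilde V$ is
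\[
-(w^k\widetilde U-qA_k)\widetilde V+\widetilde U(w^k\widetilde V-qB_k)=q\,(A_k\widetilde V-B_k\widetilde U).
\]
It has degree at most $2n$. So $A_k\widetilde V-B_k\widetilde U$ has degree less than $n$, and equals $A_k\widetilde V\bmod\widetilde U$. Multiplying by $q$ and taking the top $n$ coefficients is a unitriangular operation. The polynomial $A_k$ has degree $k-1$ and the same leading coefficient as $\widetilde U$. Finally, multiplication by $\widetilde V$ on $\R[w]/(\widetilde U)$ has determinant equal to the product of the values of $\widetilde V$ at the roots of $\widetilde U$. This proves the claim.

Our map is rational of bounded degree. By B\'ezout's theorem, each point has $O(1)$ preimages at which the Jacobian is nonzero. Changing variables, the set of $a$ satisfying \eqref{eq:box} and \eqref{eq:reslower} has volume $\ll\ell_1^n\alpha_1\cdots\alpha_n/|\Res(U',V')|$. Sum over $x$ and $x'$, and divide by $\vol\mathfrak A$.
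\end{proof}

There are about $\ell_1^{-n-1}$ choices of $U$, so after Lemma \ref{lem:volume} we still need to save one factor $\ell_1$. It comes from the equation $\langle U,V\rangle=1$ and the divisor bound.

\begin{lemma}\label{lem:count}
For $|\det h|\asymp Y$ we have
\[
\int_{1/2}^2\avg_{a\in\mathfrak A}\cN_r(h\zeta a)\frac{d\zeta}\zeta\ll T^\eps\int_{1/4}^4\cK_r(h\zeta)\frac{d\zeta}\zeta .
\]
\end{lemma}
\begin{proof}
The left side is at most the integral of $\sum P(U,V)$, taken over the pairs
\[
U=\zeta^{-1}U^\flat+bQ,\qquad V=\zeta V^\flat+b'Q,
\]
where $U^\flat\in L_0(h)$, $V^\flat\in L_0^*(h)$ and $b,b'\in\Z$. By \eqref{eq:pairing} these satisfy
\[
bb'=t:=1-\langle U^\flat,V^\flat\rangle .
\]
In the variable $w$ we have $U(0)=b\ell_1\ell_2$ and $V(0)=b'\ell_1\ell_2$. In particular $b,b'\ll r^n$. Below, $K_1$ and $K_2$ are evaluated at $h\zeta$.

First consider the pairs with $|b|\leq1/\ell_2$ or $b'=0$. Then $U$ or $V^*(U)$ has constant term $O(\ell_1)$. By Lemma \ref{lem:volume}, each $U$ admits $O(K_2)$ choices of $V$.

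For the remaining pairs, $t$ is a nonzero integer of size $T^{O(1)}$. So $(U^\flat,V^\flat)$ leaves $O(T^\eps)$ choices of $b$. Let $b_1$ be any integer with $\lambda=b_1/b\in[1,2]$. The map $(U,V)\mapsto(\lambda U,V/\lambda)$ commutes with the action of $a$, and preserves admissibility once the compact set in (i) is enlarged. It replaces $(\zeta,b,t/b)$ by $(\zeta/\lambda,b_1,t/b_1)$. Average over $b_1$, sum over the divisors $b$, and rename $b_1$ as $b$. With $P$ now referring to the enlarged set, these pairs contribute
\[
\ll T^\eps\int_{1/4}^4\sum_{\substack{U\in L(h\zeta)\\|b|>1/\ell_2}}\frac1{|b|}\sum_{\substack{V\in L^*(h\zeta)+\R Q\\\langle U,V\rangle=1}}P(U,V)\frac{d\zeta}\zeta .
\]
Write $V=V_1-\xi Q$ with $V_1\in L^*(h\zeta)$ and $0\leq\xi<1$. Given $U$, the point $V_1$ determines $\xi$, because $\langle U,Q\rangle=b\neq0$. It lies within $O(\ell_2)$ of the segment $V^*(U)+[0,1]Q$. So there are $O(K_2/\ell_2)$ choices of $V$. Note that $1/(\ell_2|b|)=\ell_1/|U(0)|<1$.

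In both cases, then, the contribution of a given $U\in L(h\zeta)$ is
\[
\ll T^\eps K_2\Big(\frac{\ell_1}{\ell_1+|U(0)|}+\frac{\ell_1}{\ell_1+|V^*(U)(0)|}\Big)\sup_VP(U,V).
\]
The last two factors are $O(1)$, so we may raise them to a power $\sigma<1$, which we take close to $1$ in terms of $\eps$. By Lemma \ref{lem:volume}, the contribution is
\[
\ll T^\eps K_2\,\ell_1^{N}\,\mathcal G(U',V^*(U'))^\sigma
\]
for every $U'$ in the cube of side $\ell_1$ centered at $U$. Average over this cube. The cubes overlap $O(K_1)$ times, so the sum over $U$ is
\[
\ll T^\eps K_1K_2\int\mathcal G(U',V^*(U'))^\sigma dU' .
\]
The integral is over a fixed compact set as in (i). We scale $U'$ and $Q^2$ to be monic. If $C_1$ is large enough, Lemma \ref{lem:res} then shows that the integral is $O(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:spacing}]
We may assume that $|\Psi|^2$ is one of the terms of $\cB$. Then \eqref{eq:inner} and Lemma \ref{lem:shape} bound the contribution of $\cN_{\rm in}$. For $\cN_r$, apply \eqref{eq:SobH} with the box $\mathfrak A$, replace $h$ by $ha$, and insert the average over $\zeta$. By Lemmas \ref{lem:count} and \ref{lem:shape}, the contribution is $\ll T^\eps\cV_2\,\mathbb E[\cK_r]\ll T^\eps\cV_2$. Finally, sum over $r$.
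\end{proof}

\section{Completion of the proof}
Choose a smooth function $\omega\geq0$ supported on $[1/2,2]$ with $\sum_Y\omega(y/Y)=1$, where $Y$ runs over the powers of $2$. In the notation of Lemma \ref{lem:period},
\[
I(0)=\sum_Y\cP(Y),\qquad\cP(Y)=\int_{\Gamma_H\backslash H}\Phi_f(h)\Psi(h)\,\omega\Big(\frac{|\det h|}Y\Big)dh .
\]
Lemmas \ref{lem:period} and \ref{lem:local} give
\begin{equation}\label{eq:LtoI}
z_\Pi^{-1}|L(1/2,\Pi\times\pi)|\ll R^D|I(0)| .
\end{equation}
Since $|\nu_j+\mu_k|\asymp T$, the same lemmas and Lemma \ref{lem:convexity} give $I(s)\ll R^{-D}T^{D/2+\eps}(1+|s|)^A$ on both lines $\Re s=\pm(1/2-\eps)$. By Mellin inversion,
\[
\cP(Y)\ll R^{-D}T^{D/2+\eps}\min(Y,1/Y)^{1/2-\eps}.
\]
Hence the $Y$ outside $[W^{-D},W^D]$ contribute $\ll R^{-D/2}T^\eps$ to $I(0)$.

For each of the remaining $O(\log T)$ values of $Y$, we apply Cauchy's inequality with the weight $\cN(h)$. Propositions \ref{prop:sieve} and \ref{prop:spacing}, together with \eqref{eq:vol}, give
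\begin{equation}\label{eq:key}
\Big(\int_{\Gamma_H\backslash H_Y}|\Phi(h)\Psi(h)|\,dh\Big)^2\ll T^\eps\cV_1\cV_2\ll T^\eps R^{-D}.
\end{equation}
In the cuspidal case we conclude that $I(0)\ll R^{-D/2}T^\eps$. By \eqref{eq:LtoI},
\[
L(1/2,\Pi\times\pi)\ll R^{D/2}T^\eps=T^{\frac{n^2(n+1)}{4n+2}+\eps},
\]
which is Theorem \ref{thm:RS}.

In the Eisenstein case, \eqref{eq:key} holds for every $\beta$. By duality, $\int_\Omega|\cP(Y)|^2d\nu\ll T^\eps R^{-D}$. Also $z_\Pi^{-1}\asymp\prod_{j<k}|\nu_j-\nu_k|$ on $\Omega$. So \eqref{eq:LtoI} gives
\begin{equation}\label{eq:moment}
\int_\Omega\prod_{j=1}^N|L(1/2+i\nu_j,\pi)|^2\prod_{j<k}|\nu_j-\nu_k|^2\,d\nu\ll R^DT^\eps .
\end{equation}

It remains to extract a single value. Let $\omega_0$ be a smooth function on $[0,\infty)$, supported on $[0,2]$ and equal to $1$ near $0$. Put
\[
\mathcal L(t)=\sum_{m\geq1}\frac{\lambda_\pi(m)}{m^{1/2+it}}\,\omega_0\Big(\frac m{T^{2n}}\Big),
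\]
where the $\lambda_\pi(m)$ are the coefficients of $L(s,\pi)$. Trivially $\mathcal L(t)\ll T^{3n}$ for real $t$. For $|t|\leq T^{1/2}$, a contour shift and the functional equation give $\mathcal L(t)=L(1/2+it,\pi)+O(1)$.

Fix an integer $k>3n/\eps$. Let $M$ be the maximum of $|\mathcal L(t)(\sin t/t)^k|$ on $\R$, attained at $t_0$. Then $L(1/2,\pi)\ll M+1$. We may assume that $M$ exceeds a large constant, and then $|t_0|\leq T^\eps$. The function $\mathcal L(t)(\sin t/t)^k$ has exponential type $O(\log T)$. By Bernstein's inequality, $|L(1/2+it,\pi)|\gg M$ on an interval of length $\gg1/\log T$ centered at $t_0$. Apply \eqref{eq:moment} to $\pi\otimes|\det|^{it_0}$, with $2\kappa$ in place of $\kappa$. This gives $M^{2N}\ll R^DT^\eps$, and so
\[
L(1/2,\pi)\ll R^{n/4}T^\eps=T^{\frac n4-\frac n{8n+4}+\eps}.
\]
This proves Theorem \ref{thm:main}.

\section{Loose ends}
We close with some questions that the argument leaves open.
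\begin{enumerate}
\item We used the unitary principal series to construct the test vectors and in Lemmas \ref{lem:norms} and \ref{lem:period}. Does Theorem \ref{thm:main} hold in the full generality of \cite{N2}?
\item Is the second moment of $L(1/2,\Pi\times\pi)$, over $\Pi$ in a unit spectral box at height $R=T^{2n/(2n+1)}$, bounded by $R^DT^\eps$? For $n=2$ this is the family of \cite{Yo}. One would have to allow $\theta$ to be non-nilpotent, and to treat the extreme values of $Y$ on average.
\item Can one take $\Pi$ cuspidal and $\pi$ Eisenstein? With a suitable substitute for Lemma \ref{lem:cusp}, this should slightly improve Theorem \ref{thm:main} in the $t$-aspect.
\item The bound \eqref{eq:key} uses no cancellation in the period. Can such cancellation give a saving that grows with $n$?
\end{enumerate}

\end{document}
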